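# Forcing the Ultrapower Axiom

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Ultrapower Axiom yields a detailed theory of supercompact cardinals, but it has not been known to be consistent with one. We show that every model of GCH has a class forcing extension in which the Ultrapower Axiom holds and all supercompact and extendible cardinals are preserved. It follows that the Ultrapower Axiom together with a strongly compact cardinal is equiconsistent with a supercompact cardinal. The proof uses no inner model theory.

## 1 Introduction

*Is the Ultrapower Axiom consistent with a supercompact cardinal?* The Ultrapower Axiom (UA) asserts that any two wellfounded ultrapowers of the universe have a common internal ultrapower. Goldberg abstracted it from the comparison process of inner model theory and showed that it settles questions about very large cardinals that ZFC leaves open. For example, under UA the least strongly compact cardinal is supercompact, and every other one is supercompact or a limit of supercompact cardinals [7]. These cardinals lie far beyond the known canonical inner models, so the consistency of the hypotheses has remained open. It is suggested in [7] that only a canonical inner model could account for it.

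The known models of UA with measurable cardinals come from inner model theory or determinacy. Woodin showed that HOD satisfies UA under $\mathrm{AD}^+ + V=L(P(\mathbb R))$; see [9]. Ben-Neria and Kaplan [4], building on Friedman–Magidor [6], preserved UA while violating GCH at a measurable cardinal. Kaplan [10] preserved UA together with a strong cardinal. Both constructions force over canonical inner models. At the level of supercompactness, Apter and Shelah [2] forced the level-by-level equivalence with strong compactness. The results of [1] take another consequence of UA, the uniqueness of normal measures of order zero, as a hypothesis.

In this paper we force UA outright.

**Theorem 1.1 (GCH).** *There is a definable class forcing $\mathbb P$ that preserves ZFC, GCH, cofinalities, supercompact cardinals and extendible cardinals, and forces the Ultrapower Axiom.*

GCH can be forced while preserving all supercompact cardinals [14]. Combining this with Goldberg's theorem on the least strongly compact cardinal, we obtain:

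**Corollary 1.2.** *The following theories are equiconsistent:*

1. *ZFC + there is a supercompact cardinal.*
2. *ZFC + UA + GCH + there is a supercompact cardinal.*
3. *ZFC + UA + there is a strongly compact cardinal.*

By Menas [13], the least measurable limit of supercompact cardinals is strongly compact but not supercompact. So the exceptional case of the main theorem of [7] can occur, as predicted there:

**Corollary 1.3.** *If a supercompact limit of supercompact cardinals is consistent, then UA is consistent with a strongly compact cardinal that is not supercompact.*

At each regular cardinal, our forcing adds Cohen functions and forbids certain countable patterns among their values. This tends to destroy all countably complete ultrafilters. It also adds generic filters over certain small transitive models. Some of these create ultrafilters, each belonging to the ultrapowers by the later ones. Section 5 shows that enough is created to preserve supercompactness. Section 7 shows that the only ultrafilters in the extension are finite iterations of the ones created in this way, and UA follows.

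Several ingredients have precedents. Destroying measurability generically and restoring it by further forcing goes back to Kunen [11]. Our markers are strongly generic conditions in the sense of Mitchell [15]. The reduction of dense sets is in the style of Jensen coding [3]. Copying a generic filter from a collapsed hull resembles the condensation forcing of Friedman–Holy [5], and embeddings are lifted by Silver's method of master conditions.

## 2 Preliminaries

### 2.1 Ultrapowers and large cardinals

For an elementary embedding $h:N\to N^*$ and $X\subseteq N^*$, let $\mathrm{Hull}(h,X)$ be the class of all $h(f)(a)$ with $f\in N$ and $a\in X^{<\omega}$. We call $h$ an *ultrapower embedding* if $N^*=\mathrm{Hull}(h,X)$ for some finite $X$. It is *internal* if it is the ultrapower by an ultrafilter in $N$. All models are transitive unless stated otherwise.

**Ultrapower Axiom.** For any ultrapower embeddings $j_0:V\to N_0$ and $j_1:V\to N_1$, there are internal ultrapower embeddings $i_0:N_0\to N$ and $i_1:N_1\to N$ with $i_0\circ j_0=i_1\circ j_1$.

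We use two standard facts about the Rudin–Keisler order (see [8]). Equivalent ultrafilters have the same ultrapower, and the strict order is wellfounded on countably complete ultrafilters.

We also use Magidor's theorem [12]: $\kappa$ is supercompact if and only if for every $\alpha>\kappa$ there are $\bar\alpha<\kappa$ and an elementary $e:V_{\bar\alpha}\to V_\alpha$ sending its critical point to $\kappa$. If $\kappa$ is supercompact, such embeddings exist into any large $H(\chi)$, with any given element in their range.

### 2.2 Easton sets

A set $E$ of ordinals is *Easton* if $|E\cap\rho|<\rho$ for every uncountable regular $\rho$. A function $\theta$ whose values are infinite regular cardinals is *thin* if $|\{x:\theta(x)<\rho\}|<\rho$ for every uncountable regular $\rho$.

**Lemma 2.1.** *Every Easton set $E$ of ordinals above $\omega$ carries a thin function with $\theta(\alpha)<\alpha$. For an infinite cardinal $\gamma$, every set of size at most $\gamma$ carries a thin function with values at most $\gamma$.*

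*Proof.* We use induction on $\sup E$. A largest element can be given the value $\omega$. If there is none, then $\sigma=\sup E$ is singular. Fix an increasing cofinal sequence $\langle\sigma_x:x<\mathrm{cf}\,\sigma\rangle$ above $\mathrm{cf}\,\sigma$, and thin functions $\theta_x$ for $E\cap\sigma_x$. Use $\theta_0$ below $\sigma_0$. Elsewhere let $\theta(\alpha)=\max(\mathrm{cf}\,\sigma,\theta_x(\alpha))$, where $x$ is least with $\alpha<\sigma_x$.

For the second statement, apply the first to the interval $(\gamma,\gamma\cdot2)$. ∎

Given an ultrapower embedding $h:N\to N^*$, let $\nu(h)$ be the least infinite ordinal $\nu$ such that $N^*=\mathrm{Hull}(h,\nu+1)$ and $\nu\in h(E)$ for some Easton set $E$ of $N$.

**Lemma 2.2.** *If $\nu=\nu(h)>\omega$, then $\nu$ is regular in $N^*$. Moreover, there is $y<\nu$ such that $N^*=\mathrm{Hull}(h,\{y\})$ and $\mathrm{Hull}(h,\{\nu\})\cap\nu\subseteq y$.*

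*Proof.* By minimality $\nu$ is a limit ordinal. Take $\theta$ for $E$ as in Lemma 2.1 and let $\rho=h(\theta)(\nu)<\nu$. The fiber of $h(\theta)$ over $\rho$ has size at most $\rho$, so $\nu\in\mathrm{Hull}(h,\rho+1)$. Hence $N^*$ is generated by finitely many ordinals below some $\beta\in(\rho,\nu)$.

For any function $f\in N$ whose values are sets of ordinals, the set
$$\{\alpha:\exists x\in E\ (\alpha\in f(x),\ \theta(x)<\alpha,\ |f(x)|<\alpha)\}$$
is Easton. By minimality of $\nu$, no $\alpha\in[\beta,\nu)$ belongs to a set in $\mathrm{Hull}(h,\{\nu\})$ of size less than $\alpha$.

Applying this to singletons gives $\mathrm{Hull}(h,\{\nu\})\cap\nu\subseteq\beta$. Applying it to a cofinal subset of $\nu$ shows that $\nu$ is regular. Now let $y\in[\beta,\nu)$ code the generators. ∎

### 2.3 Structures

From now on we assume GCH. A *structure* is a transitive set $K$ satisfying:

- ZFC without Power Set, with Collection and Wellordering;
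- there is a largest cardinal $t^K$, which is regular and uncountable;
- $H(t^K)$ is a set, and GCH holds below $t^K$.

For example, $H(\mu^+)$ is a structure when $\mu$ is regular and uncountable. If $\mu=t^K$, we read $H(\mu^+)^K$ as $K$ and $\mu^{+K}$ as its height.

Sections 3 and 4 can be carried out in any structure $K$ for cardinals up to $t^K$. They refer to their own relativizations to smaller structures. Formally, the definitions are made by recursion on rank, and in each proof we assume that the structures mentioned satisfy the results of these sections.

## 3 The forcing

### 3.1 Conditions

The forcing $\mathbb P$ is an Easton support iteration whose *stages* are the uncountable regular cardinals. We write $\mathbb P_\gamma$ for the part below $\gamma$, $G_\gamma$ for its generic filter, and $G(\mu)$ for the filter added at stage $\mu$. Names at stage $\mu$ are taken from $H(\mu^+)$. Thus $\mathbb P_\mu$ is a definable subset of $H(\mu)$, and $\mathbb P_{\omega_1}$ is trivial.

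Fix a stage $\mu$ and work in $V[G_\mu]$. The next two definitions are made by simultaneous recursion on length.

**Definition 3.1.** A *precondition* of length $\ell<\mu^+$ is a pair $p=(T,f)$. The *template* $T$ is a function on a closed cofinal subset $C$ of $\ell$. The function $f$ is defined on a subset of $C$ of size less than $\mu$, called the *support*. Each initial segment $p\restriction i=(T\restriction i,f\restriction i)$ of length less than $\ell$ must be a condition. The template declares each $i\in C$ to be of one of three kinds.

1. *Cohen coordinate.* Here $p\restriction i$ has length $i$. The template specifies a set $B_i$ of at most $\mu$ pairs $(\beta,r)$, where $\beta<\mu$ and $r$ is a condition of length at most $i$. If $B_i=\emptyset$, we call $i$ a *blank*. If $i$ is in the support, then $f(i)\in\mu^{<\mu}$; we call $f(i)$ a *string* of $p$.

2. *Ladder.* The template specifies $\langle(i_n,\varepsilon_n):n<\omega\rangle$, where the $i_n$ are Cohen coordinates increasing to $i$ and $\varepsilon_n<2$. If $i$ is in the support, then so is every $i_n$, the value $f(i)$ is an ordinal below $\mu$, and the following *ladder requirement* holds.

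   > Suppose $\beta\ge f(i)$ and $\beta\in\operatorname{dom}f(i_n)$ for all large $n$. Then for infinitely many $n$, either $f(i_n)(\beta)$ does not have parity $\varepsilon_n$, or $p\restriction i_n$ excludes $\beta$ from $B_{i_n}$.

3. *Marker.* The template specifies a structure $M\in V$ of size $\mu$, closed under ${<}\mu$-sequences in $V$, with $\mu\le t^M$ and $i=\mu^{+M}$. We require $p\restriction i\in M[G_\mu]$. We also require that the conditions of stage $\mu$ in the sense of $M[G_\mu]$ are exactly the conditions that belong to $M[G_\mu]$.

   If $t^M=\mu$, the marker is *plain*, and $f(i)$ carries no information. Otherwise it is *active*. The template then also specifies a forcing $R\in M$ as in Definition 3.7, which consists of the stages of $\mathbb P^M$ below $t^M$ followed by one more step. In this case $f(i)$ is a sequence of coordinates above $\mu$ such that $(p\restriction i)^\frown f(i)\in R/G_\mu$. If $i$ is outside the support, we read $f(i)$ off the weakest element of $R$ and impose the same requirement.

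Finally, the support must split into finitely many intervals, on each of which all strings have the same length. The *height* of $p$ is the largest length of a string.

The set $C$ is bounded below each marker, so every marker has a *gap* below it.

**Definition 3.2.** We set $q\le p$ if:

- the template, support and strings of $q$ extend those of $p$;
- $q$ keeps the values of $p$ at ladders, and is at least as strong in $R/G_\mu$ at active markers;
- whenever $q$ has new coordinates in the gap below a marker of $p$, that marker is in the support of $q$.

The *cone* of $p$ is the set of preconditions $q\le p$ of the same length. We say $p\restriction i$ *excludes* $\beta$ from $B_i$ if no element of its cone lies below an $r$ with $(\beta,r)\in B_i$.

A precondition is a *condition* if its cone forces that the generic filter is $\mu$-directed. This means that every subset of the filter of size less than $\mu$ in the extension has a lower bound in the filter. Stage $\mu$ forces with the set of all conditions.

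An element of the cone of a condition is again a condition.

A *segment* is a forcing of the form $\mathbb P_\gamma$, or $\mathbb P_\gamma*\mathrm{cone}(\dot v)$ for a name $\dot v$ for a precondition of stage $\gamma$, possibly restricted below one of its elements. It is *good* if it forces the following.

**(D1)** For each regular $\theta<\gamma$, every $\theta$-sequence of elements of $V$ is the value of a $\mathbb P_{\theta^+}$-name involving at most $\theta$ conditions.

**(D2)** Each $G(\mu)$ is $\mu$-directed.

A good segment preserves cofinalities and adds no ${<}\mu$-sequences over $V[G_\mu]$. For sequences of singular length, apply (D1) to the pieces and then to the sequence of their names. For the same reason, if $M$ is the structure at a marker of stage $\mu$, then $M[G_\mu]$ remains closed under ${<}\mu$-sequences.

Until Theorem 4.6 is proved, statements about stage $\mu$ assume that $\mathbb P_\mu$ is good.

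**Lemma 3.3.** *Let $p$ be a precondition. Each of the following operations produces an element of its cone.*

1. *Replace $p\restriction i$ by an element of its cone, where $i$ is not a ladder in the support.*
2. *For a marker $\xi$ with structure $M$, replace $p\restriction\xi$ by a stronger condition in $M[G_\mu]$ of successor length, and add $\xi$ to the support.*

*Proof.* An element of a cone is determined by fewer than $\mu$ pieces of data, each lying in $H(\mu)$ or in the generic extension of the structure at a marker. So the new initial segment belongs to $M'[G_\mu]$ for the structure $M'$ at any later marker. The requirement at a later ladder concerns only a tail of that ladder, and exclusion persists under extension. The lemma follows by induction on length. ∎

Consequently, if $\xi$ is a marker of $G(\mu)$, then $G(\mu)\cap M[G_\mu]$ is generic over $V[G_\mu]$ for stage $\mu$ of $\mathbb P^M$. If $\xi$ is active, we obtain a $V$-generic $g\subseteq R$ extending it.

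A single string can always be added or lengthened. So each Cohen coordinate $i$ of $G(\mu)$ determines a function $X_i:\mu\to\mu$. It also determines the set
$$B_i^G=\{\beta:\exists r\in G(\mu)\ (\beta,r)\in B_i\}.$$

**Lemma 3.4.** *If $\langle(i_n,\varepsilon_n):n<\omega\rangle$ is a ladder of $G(\mu)$, then only boundedly many $\beta<\mu$ satisfy, for every $n$, that $\beta\in B^G_{i_n}$ and $X_{i_n}(\beta)$ has parity $\varepsilon_n$.*

*Proof.* Let $\delta=\sup_n i_n$, and let $p$ have this ladder outside its support. Since $p\restriction\delta$ is a condition, we can extend it so that all the $i_n$ are in the support. We can then add $\delta$ to the support, with $f(\delta)$ equal to the height. So some element of $G(\mu)$ has $\delta$ in its support.

Given $\beta\ge f(\delta)$, directedness at length $\delta+1$ yields an element of $G(\mu)$ with $\beta\in\operatorname{dom}f(i_n)$ for all $n$. Apply its ladder requirement. ∎

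### 3.2 Sites and tops

Let $G$ be generic for a segment. Its *places* are the spots at which a template can be lengthened. They are divided into *sites* and *tops*. Each place $s$ comes with a structure $K_s$ with largest cardinal $\mu_s$, a generic $G_s\subseteq\mathbb P^{K_s}_{\mu_s}$, and a filter $G(s)$ of conditions of stage $\mu_s$ in $W_s=K_s[G_s]$.

1. Each stage $\mu$, other than a final cone, has a site called its *end*. Here $K_s=H(\mu^+)^V$, $G_s=G_\mu$ and $G(s)=G(\mu)$.
2. Each marker $\xi$ of $G(\mu)$, with structure $M$, has a site called its *gap*. Here $K_s=H(\mu^+)^M$, $G_s=G_\mu$ and $G(s)=G(\mu)\cap W_s$. From the point of view of $M$, this site is the end of stage $\mu$.
3. An active marker $\xi$ with generic $g$ also has a top $d$. Here $K_d=M$, $G_d=g_{t^M}$, and $G(d)$ is generated by the last coordinates of elements of $g$. The filter $g$ will be the union of generics $g\restriction i$ for segments of $M$. The places of the models $M[g\restriction i]$ at stages above $\mu$ also count as places of $G$.

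The places in (2) and (3) *lie under* $\xi$. They have *degree* $\mu$, while the end of stage $\mu$ has degree $\mu^+$.

**Definition 3.5.** An *internal family* is a function $x\in V[G]$ on a set of places, with $x(s)\in W_s$, such that:

- the stages of $G$ involved form an Easton set;
- fewer than $\mu$ markers are involved at each stage $\mu$;
- for each active marker at stage $\mu$, the part of $x$ at stages above $\mu$ of its structure is an internal family of some $M[g\restriction i]$.

An *internal set* is the domain of an internal family.

Choices can be made internally: choose within each $M[g\restriction i]$ by induction, and then choose in $V[G]$.

For $p\in G$, the *places of $p$* are the ends of the stages in its support, the gaps and tops of the markers in the supports of the $p(\mu)$, and so on recursively. They form an internal set. At each such place, $p$ determines a condition $p(s)\in G(s)$; at the gap of $\xi$ this is $p(\mu)\restriction\xi$. Let $\ell_p(s)$ be the length of $p(s)$, and let $\ell_p(s)=0$ at other places.

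We often use the following consequence of Lemma 3.3. Suppose $G_s$ has been obtained by forcing below $p$ along the finite chain of markers leading to $s$. Then it extends to a generic filter containing $p$. So whatever $p$ forces about $W_s$ is already true at that point.

### 3.3 Points

A point is an abstract version of the map $x\mapsto e(x)(s^*)$, where $e$ is an elementary embedding and $s^*\in e(I)$.

**Definition 3.6.** Let $K$ be a structure, let $t=t^K$, and work in $K[g_t]$, where $g_t\subseteq\mathbb P_t^K$ is generic. Let $\mu<t$ be a stage and $I$ an internal set of sites of degree at most $\mu$. A *point of level $\mu$* on $I$ is a function $k$, defined on all internal families on $I$, with the following properties.

1. If $\varphi$ is $\Delta_0$ and $\varphi(x_1(s),\dots,x_n(s))$ holds for all $s\in I$, then $\varphi(k(x_1),\dots,k(x_n))$ holds.
2. It sends the families $\mu_s$, $H(\mu_s)^{K_s}$ and $G_s$ to $t$, $H(t)^K$ and $g_t$.
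3. For each regular $\theta<\mu$, almost every $s$ has degree greater than $\theta$.

Here "almost every" refers to the ultrafilter of internal sets whose characteristic functions $k$ sends to $1$. We say that $k$ *concentrates on* these sets and their supersets. By (1), Łoś's theorem holds for $\Delta_0$ formulas, and $k$ commutes with $\omega$-sequences.

A precondition $u$ of stage $t$ *fits* $k$ if $u\le k(r)$ for every internal family $r$ with $r(s)\in G(s)$, and the length $\eta$ of $u$ is the supremum of the lengths of these $k(r)$.

In this case $\operatorname{cf}\eta=\mu$. Indeed, there are at most $\mu$ such families. Given fewer than $\mu$ ordinal-valued families $f_a$, take a thin function $\theta$ on their index set with values below $\mu$. Then
$$f(s)=\sup\{f_a(s)+1:\theta(a)<\deg s\}$$
is internal and exceeds each $f_a$ almost everywhere.

**Definition 3.7.** The forcing $R$ at an active marker of stage $\mu$ has the following form. In $M$, with $t=t^M$, some $u_0\in\mathbb P_t$ forces that $\dot k$ is a point of level $\mu$ and that $\dot u$ is a precondition of length $\eta$ fitting $\dot k$.

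The elements of $R$ are the pairs $(w,\dot w)$ such that $w\le u_0$ forces $\dot w\in\mathrm{cone}(\dot u\restriction i)$ for some Cohen coordinate $i$ of $\dot u$. We require $i$ to be so large that the strings of $\dot u$ from $i$ on all have the same length. The order is that of the iteration.

For the top $d$ of this marker, we write $k_d$ for the point, $u_d$ for the precondition, and $\alpha_d$ for the eventual length of its strings.

We do not assume that $u_d$ is a condition, although its proper initial segments are. An element of $R$ can always be lengthened by attaching a piece of $u_d$, since it stops just before a Cohen coordinate. Thus $g$ induces generics $g\restriction i$ for the segments $\mathbb P_t*\mathrm{cone}(\dot u\restriction i)$ of $M$. This completes the definition of $\mathbb P$.

## 4 Distributivity

### 4.1 Consequences of goodness

In this subsection $G$ is generic for a good segment. By the closure of the structures at markers, each $k_d$ is then defined on all internal families of $V[G]$ with the appropriate domain.

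A *local name* for an internal family $x$ is a sequence $\langle\dot y_\mu\rangle\in V$ with Easton domain. Here $\dot y_\mu$ is a $\mathbb P_\mu$-name for a list containing the values of $x$ at the end and the gaps of stage $\mu$. For each active marker involved, the list also contains a name in $M$ for the value at its top, and a local name in $M$ for the remaining values under it. Thus a local name computes $x(s)$ from $G_s$ alone.

**Lemma 4.1.** *Every internal family has a local name.*

*Proof.* By induction in the structures, each required list $y_\mu$ exists. It has fewer than $\mu$ entries, so it belongs to $V[G_\mu]$. Put $y_\mu=\emptyset$ outside the Easton set $E$ of stages involved.

We find a sequence of names in $V$ by induction on $\gamma=\sup E$. The only nontrivial case is that $\gamma$ is singular, say of cofinality $\theta$. By induction there are sequences $z_a\in V$ that work below $\gamma_a$, where $\langle\gamma_a:a<\theta\rangle$ is cofinal in $\gamma$ and $\gamma_0>\theta$.

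By (D1), $\langle z_a:a<\theta\rangle$ has a $\mathbb P_{\theta^+}$-name involving only $\theta$ possible values. Above $\theta$, mix these possibilities; the union of their domains is Easton there. At the remaining stages use $z_0$. ∎

**Lemma 4.2.** *If $r$ is an internal family with $r(s)\in G(s)$, then some $q\in G$ has every $s\in\operatorname{dom}r$ among its places and satisfies $q(s)\le r(s)$.*

*Proof.* By induction in the structures, one element of $G(\mu)$ takes care of all the places under a given marker. By (D2), one element $r_\mu\in G(\mu)$ takes care of stage $\mu$.

The proof of Lemma 4.1 gives a sequence of names $\dot r_\mu$ in $V$. Any condition forcing that all the $\dot r_\mu$ are in the generic filter can be extended at all stages simultaneously to lie below them. Apply genericity. ∎

**Lemma 4.3.** *Let $\langle x_d:d\in J\rangle$ be an internal family on a set of tops, with $x_d\in\operatorname{dom}k_d$. Then there is an internal family $y$ with $|y(s)|\le\mu_s$ such that, for each $d\in J$, we have $x_d(s)\in y(s)$ for $k_d$-almost every $s$.*

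*Proof.* First consider the tops in $J$ that belong to markers of $G$ itself. They carry a thin function $\theta$ with $\theta(d)$ below the stage of the marker. To get one, apply Lemma 2.1 to the set of stages and to the set of markers at each stage, and take the maximum. Put
$$y_0(s)=\{x_d(s):s\in\operatorname{dom}x_d,\ \theta(d)<\deg s\}.$$
Fewer than $\rho$ tops contribute to sites of degree at most $\rho$, for each uncountable regular $\rho$. So $y_0$ is internal on the set where it is nonempty, and $|y_0(s)|\le\mu_s$. It works for these tops by Definition 3.6(3).

Every other top lies under a marker $\xi$, and its point concentrates on sites under $\xi$. For these, apply the lemma in the structure at $\xi$, and take the union with $y_0$. ∎

**Definition 4.4.** Let $q\le p$ in any segment. We say $q$ *overtakes* $p$ if it forces the following.

1. At each site $s$ of $p$, we have $\ell_q(s)>\ell_p(s)$.
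2. At each top $d$ of $p$, we have $\ell_q(d)>k_d(\ell_p)$ and $k_d(\ell_q)>\ell_p(d)$.
3. For each precondition $p(\mu)$ or $p(s)$, all its strings are lengthened in $q$ beyond its height.

It overtakes $p$ *above $\theta$* if these hold at the stages above $\theta$ and under their markers.

Clause (2) makes sense even before the segment is known to be good. The relevant restrictions of $\ell_p$ and $\ell_q$ are computed from parts of $p$ and $q$ that belong to $W_d$. Overtaking persists when $q$ is extended.

We say that *overtaking is dense* in a segment if each of its elements is overtaken by another.

**Lemma 4.5.** *Overtaking is dense in a good segment.*

*Proof.* Let $p\in G$. For each top $d$ of $p$, choose internally an ordinal-valued $x_d$ with $k_d(x_d)>\ell_p(d)$. By Lemma 4.3, one internal function $f$ satisfies $k_d(f)>\ell_p(d)$ for all these $d$.

By genericity and (D2), at each place there is a condition in the generic filter whose length exceeds the required bounds, including $f$, and whose strings are long enough. Lemma 4.2 gives a single $q\in G$ below all of these and below $p$. Extend $q$ to force this. ∎

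### 4.2 Canonical bounds

Let $\theta$ be regular. Let $F\in V[G_{\theta^+}]$ be a directed subset of a segment, of size at most $\theta$, whose members restrict to elements of $G_{\theta^+}$. Suppose each member is overtaken above $\theta$ by another.

We try to build the *canonical bound* of $F$ by recursion on the stages $\mu>\theta$. Work in $V[G_\mu]$, where $G_\mu$ contains the part already built.

- Take the union of the templates and put a blank at each new limit point. This includes the supremum of the lengths, if it is not attained.
- Take the union of the supports and of the strings.
- Under each active marker, follow the same recipe. This can be done in $M[G_\mu]$, which contains all the data.
- At a top $d$, omit the final blank. The union has some length $\delta$, which is less than the length of $u_d$ by the cofinality computation in Section 3.3. Continue with $u_d$ until just before its first Cohen coordinate at or after $\delta$.

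Each new limit point is $\sup_{p\in F}\ell_p(s)$ for some site $s$. Indeed, unless it is at the end, it lies in a gap of all sufficiently strong members of $F$, and the markers above these gaps stabilize.

By overtaking, all the strings in a union have the same length. Each instance of a ladder requirement in the union is then an instance of one in a member of $F$.

We will see that preconditions of successor length are conditions. Granting this, the construction succeeds provided the following hold at each step.

**(B1)** At each site $s$, the union of length $\sup_{p\in F}\ell_p(s)$ is a condition.

**(B2)** At each top $d$, if $\sup_{p\in F}\ell_p(d)$ is a ladder in the support of $u_d$, then its requirement is met.

The same is true if we replace some of the new blanks by ladders given by a local name.

### 4.3 The distributivity theorem

**Theorem 4.6.**

1. *Every $\mathbb P_\gamma$ is good.*
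2. *A precondition is a condition if its length is a successor ordinal, or has a closed unbounded subset containing no ladder.*
3. *If overtaking is dense in $\mathbb P_\mu*\mathrm{cone}(\dot v)$, then $\dot v$ is forced to be a condition.*

*Proof.* We argue by induction on stages, and within a stage by induction on length. Steps 1–3 show that the segment $S$ under consideration is good if overtaking is dense in it. Step 4 verifies this hypothesis in cases (1) and (2).

For regular $\theta$, write $q\le_\theta p$ if $q\le p$, the two agree below $\theta$, and $q(\theta)$ differs from $p(\theta)$ only by an end-extension of its template. For $\theta=\omega$ this is just $q\le p$.

*Step 1: reducing a dense set.* Let $D$ be dense below $p$, and let $\theta$ be uncountable. Let $\bar D$ be the set of restrictions to $\theta^+$ of elements of $D$ below $p$. Take $M\prec(H(\theta^+),\in,\bar D)$ transitive, of size $\theta$, closed under ${<}\theta$-sequences, and containing $p\restriction\theta^+$.

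Append a blank and a plain marker for $M$ to $p(\theta)$. By Lemma 3.3, this forces that $G_{\theta^+}\cap M$ is $V$-generic for $\mathbb P^M_{\theta^+}$. Choose a maximal antichain of this forcing below $p\restriction\theta^+$ inside $\bar D\cap M$. For each element of the antichain choose a witness in $D$, and mix the parts of these witnesses above $\theta$.

We obtain $q\le_\theta p$ forcing that one of at most $\theta$ specified elements of $D$ lies in $G$, and that $G_{\theta^+}$ determines which. We say that $q$ *reduces* $D$. If the elements of $D$ overtake $p$, then $q$ overtakes $p$ above $\theta$. For $\theta=\omega$, simply take $q\in D$.

*Step 2: chains.* Let $\rho\le\theta$ be a limit ordinal and let $\langle p_\nu:\nu<\rho\rangle$ be $\le_\theta$-descending. Suppose that $p_{\nu+1}$ overtakes $p_\nu$ above $\theta$. Suppose also that each limit term is the canonical bound of its predecessors, where at stage $\theta$ we take the union of the templates followed by a blank. We claim that the same construction succeeds at $\rho$.

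For (B1), there is nothing to prove if the supremum is attained. If $\operatorname{cf}\rho>\omega$, the blanks inserted at earlier limits form a club in the new length. If $\operatorname{cf}\rho=\omega$, use a cofinal $\omega$-sequence of successor ordinals. In either case (2) applies by induction.

For (B2), we may assume that $\operatorname{cf}\rho=\omega$, since otherwise the supremum has uncountable cofinality. Pass to a cofinal subsequence, write $\ell_n$ for its length functions, and let $\delta(s)=\sup_n\ell_n(s)$. Overtaking gives
$$\sup_n\ell_n(d)=\sup_n k_d(\ell_n)=k_d(\delta).\tag{$*$}$$
For $k_d$-almost every $s$, the supremum $\delta(s)$ is not attained and $\deg s>\theta$. At every such $s$ we have already put a blank at $\delta(s)$. Since $u_d$ fits $k_d$, it has a blank at $k_d(\delta)$. So (B2) holds.

The argument also applies if $p_{\nu+1}$ changes and overtakes $p_\nu$ only on an initial segment, these initial segments increase, and their limit is not a ladder. In that case we take the bound below the limit and leave the rest unchanged.

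*Step 3: goodness.* Suppose overtaking is dense in $S$. By Steps 1 and 2, a single extension of a given condition reduces any $\theta$ given dense sets. This gives (D1).

Suppose $\langle\dot r_\nu:\nu<\theta\rangle$ is forced to be a sequence from $G(\mu)$, where $\theta<\mu$ is regular. By (D1) we may assume that these are $\mathbb P_\mu$-names. Reduce the dense sets $\{q:q(\mu)\le\dot r_\nu\}$. The resulting $q(\mu)$ is a lower bound of the sequence. For sequences of singular length, bound the pieces and then bound their bounds. This gives (D2), and proves (3).

*Step 4: overtaking is dense.* If $v$ is a condition of stage $\mu$, then its cone adds no ${<}\mu$-sequences, so $\mathbb P_\mu*\mathrm{cone}(v)$ is good and Lemma 4.5 applies. Appending a blank, we see that overtaking is dense in $\mathbb P_{\mu^+}$. The case of $\mathbb P_\gamma$ for inaccessible $\gamma$ is immediate, since supports are bounded. The same is true of a cone of stage $\mu$ whose length has cofinality $\mu$.

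Consider $\mathbb P_\gamma$ for singular $\gamma$, or a cone of stage $\mu$ whose length has cofinality less than $\mu$ and a club without ladders. Let $\theta$ be the cofinality of $\gamma$ or of that length. Exhaust the segment by a continuous $\theta$-sequence of initial segments whose limits are not ladders. These are good by induction. Steps 1 and 2, applied on successive initial segments, produce a condition overtaking a given one above $\theta$. One further extension in the good segment $\mathbb P_{\theta^+}$ overtakes it everywhere.

It remains to overtake an element $p$ of a segment ending in a cone of length $i+1$. If $i$ is outside the support, or is a Cohen coordinate or a plain marker, use Lemma 4.5 below $i$. Then lengthen the strings or put a blank in the gap, as needed.

Suppose $i$ is an active marker with top $d$. After deciding its data, we may regard $p$ as an element of $R$. Lengthen its last coordinate beyond $k_d(\ell_p)$. Then apply Lemmas 4.2 and 4.5 in the corresponding segment of $M$.

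Suppose $i$ is a ladder $\langle(i_n,\varepsilon_n):n<\omega\rangle$ in the support. Let $p_0=p$. Given $p_n$, lengthen its string at $i_n$ beyond the height of $p_n$, using only values whose parity is not $\varepsilon_n$. Then overtake the initial segment of length $i_n+1$ to get $p_{n+1}$.

By Step 2 the canonical bound exists below $i$. We check the ladder requirement at a given $\beta$. If $\beta$ lies in the domain of all but finitely many of the strings of $p$ along the ladder, the requirement is inherited from $p$. Otherwise the value at $(i_n,\beta)$ has the wrong parity for all large $n$. ∎

**Corollary 4.7.** *The forcing $\mathbb P$ preserves ZFC, GCH and cofinalities, and satisfies (D1) and (D2).*

*Proof.* Steps 1 and 2 apply to a definable $\theta$-sequence of dense classes. By reflection, the chain can be built inside a sufficiently correct $V_\gamma$ with $\operatorname{cf}\gamma>\theta$. Hence $\mathbb P$ is pretame and satisfies (D1) and (D2). Power Set, GCH and the preservation of cofinalities follow from (D1). ∎

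## 5 Supercompactness

### 5.1 Master conditions

The pointwise image of a generic template need not have a club without ladders. We therefore need another way to recognize conditions, and this is the purpose of active markers.

**Theorem 5.1.** *Let $\mu$ be a stage and let $K$ be a structure closed under $\mu$-sequences, with $t=t^K>\mu$. In $K$, it is forced that every precondition of stage $t$ fitting a point of level $\mu$ is a condition.*

We prove this by induction on the rank of $K$, for all $\mu$ at once, using the following lemma.

**Lemma 5.2.** *Let $K$ and $\mu$ be as above, and assume Theorem 5.1 for all structures in $K$. Let $e:N\to K$ be elementary, with $|N|\le\mu$. Suppose that in $V[G_{\mu^+}]$ one of the following holds.*

*(A) $N=H(\lambda^{++})^V$ for a regular $\lambda$, $g=G_{\lambda^+}$, and the critical point of $e$ is at most $\lambda$ and is sent above $\mu$.*

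*(B) $N$ is the structure at an active marker of $G(\mu)$, $g$ is its generic, and $e$ is the identity on $H(\mu^+)^N$.*

*Then the canonical bound of $e[g]$ above $\mu$ exists in $K$. In case (B), its last coordinate is just the union of the last coordinates, and is only asserted to be a precondition.*

*Proof.* Note that $e\in K$, and that $e(p)\restriction\mu^+\in G_{\mu^+}$ for all $p\in g$. By genericity and elementarity, each member of $e[g]$ is overtaken by another. Since $g$ is countably directed, a supremum of lengths is either attained or of uncountable cofinality. So (B2) holds.

Suppose the construction has reached a site $s^*$ of $e(p_0)$, where $p_0\in g$, and let $u$ be the union there. We must show that $u$ is a condition.

Let $I$ be the set of sites of $p_0$. These are sites of $G_{\mu^+}$ of degree at most $\mu$. In case (B), the end of stage $\mu$ of $N$ is the gap of the marker. By Theorem 4.6, the internal families on $I$ are the same whether computed from $N$ and $g$ or in $W_{s^*}$.

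For such a family $x$, take a local name $\dot x\in N$. Let $k(x)$ be the value that $e(\dot x)$ computes at $s^*$ from $G_{s^*}$.

Suppose a $\Delta_0$ statement holds of $x_1(s),\dots,x_n(s)$ for all $s\in I$. Some $p\in g$ below $p_0$ forces this, in a segment of $N$. Then $e(p)$ forces the corresponding statement at all sites of $e(p_0)$. Since $G_{s^*}$ was built below $e(p)$, the statement holds of $k(x_1),\dots,k(x_n)$.

Thus $k$ is well defined and satisfies Definition 3.6(1), and (2) holds for the same reason. By closure, $k\in W_{s^*}$. Let $\mu'\le\mu$ be the least stage such that almost every site has degree at most $\mu'$. Restricting to those sites, we get a point of level $\mu'$.

By Lemma 4.2 in $N$, each internal family $r$ of conditions in the generic filters is extended by a member of $g$. Hence $u\le k(r)$. Conversely, $e(p)(s^*)=k(\langle p(s):s\in I\rangle)$ for $p\le p_0$ in $g$. So $u$ fits $k$.

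The structure $K_{s^*}$ belongs to $K$ and is closed under $\mu$-sequences. By hypothesis, $u$ is a condition in $W_{s^*}$. If $s^*$ is a gap, Definition 3.1(3) shows that it is also a condition in the surrounding model. This proves (B1). ∎

*Proof of Theorem 5.1.* Every element of the cone of a precondition fitting a point also fits that point. By Theorem 4.6(3) in $K$, it therefore suffices to overtake a given $(p,\dot v)$, where $p$ forces that $\dot v$ fits a point $\dot k$ of level $\mu$. We may assume that $p$ decides the length $\eta$ of $\dot v$.

Take $X\prec K$ of size $\mu$, closed under ${<}\mu$-sequences, with $\mu+1\subseteq X$ and $p,\dot v,\dot k\in X$. Since $\operatorname{cf}\eta=\mu$, the set $X\cap\eta$ is cofinal in $\eta$. Let $e:M\to K$ invert the transitive collapse of $X$.

The preimages of $p,\dot v,\dot k$ determine a forcing $R\in M$ as in Definition 3.7. Since $H(\mu^+)^M\prec H(\mu^+)$, we may append to $p(\mu)$ a blank and an active marker for $(M,R)$. Let $\dot g$ name its generic.

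Above $\mu$, take the canonical bound of $e[\dot g]$ given by Lemma 5.2(B). Its last coordinate has length $\sup(X\cap\eta)=\eta$ and lies in the cone of $\dot v$.

Each proper initial segment of $\dot v$ is a condition. So by Lemma 4.5 and genericity, for cofinally many $i<\eta$ some member of $e[g]$ overtakes $(p,\dot v\restriction i)$. Hence the bound overtakes $(p,\dot v)$ above $\mu$. One further extension in $\mathbb P_{\mu^+}$ completes the proof. ∎

### 5.2 Preservation of large cardinals

**Theorem 5.3.** *The forcing $\mathbb P$ preserves supercompact and extendible cardinals.*

*Proof.* Let $\kappa$ be supercompact, $p\in\mathbb P$, and $\alpha>\kappa$. Choose a regular $\lambda>|V_\alpha|$ with $p\in\mathbb P_{\lambda^+}$. There is an elementary
$$e:H(\bar\lambda^{++})\to H(\lambda^{++})$$
with $\bar\lambda<\kappa$ that sends its critical point to $\kappa$ and has $p$ and $\alpha$ in its range.

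Apply Lemma 5.2(A) with $\mu=\bar\lambda^{++}$. The condition $e^{-1}(p)$, followed by the canonical bound, extends $p$ and forces $e[G_{\bar\lambda^+}]\subseteq G_{\lambda^+}$. So it forces that $e$ lifts. By (D1), the lift restricts to an elementary embedding from $V[G]_{\bar\alpha}$ to $V[G]_\alpha$, where $e(\bar\alpha)=\alpha$. By density and Magidor's theorem, $\kappa$ is supercompact in $V[G]$.

Now let $\kappa$ be extendible, and choose $\lambda$ as before. Take $e:H(\lambda^{++})\to H(\lambda'^{++})$ with critical point $\kappa$ and $e(\kappa)>\lambda^{++}$. Then $p$, followed by the canonical bound, forces that $e$ lifts. ∎

## 6 Total markers

From now on $G$ is generic for $\mathbb P$, and we work in $V[G]$. Embeddings act on the classes $V$ and $G$ through their initial segments.

### 6.1 The embedding of a total marker

We define *total* markers and places by recursion. Each total place $s$ will have an elementary embedding $j_s:V[G]\to N_s$.

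The ends of the stages of $G$ are total, with $N_s=V[G]$. An active marker $\xi$ of $G(\mu)$ is total if its point concentrates on total sites. These sites are ends of earlier stages or lie under earlier markers.

**Proposition 6.1.** *Let $\xi$ be a total marker of $G(\mu)$, with structure $M$, generic $g$ and top $d$, and let $t=t^M$. There is an elementary embedding $j_\xi:V[G]\to N_\xi$, uniformly definable from $\xi$, with the following properties.*

1. *$\mu=\lambda^+$ for some $\lambda$, and $N_\xi$ is closed under $\lambda$-sequences.*
2. *$t\le j_\xi(\lambda)$. Every set of size at most $j_\xi(\lambda)$ in $N_\xi$ is contained in $j_\xi(Y)$ for some $Y$ of size at most $\lambda$.*
3. *The models $j_\xi(V)$ and $M$ have the same $H(t)$. Also $j_\xi(G)_t=g_t$, and $j_\xi(G)(t)$ generates $G(d)$.*

Before the proof, we complete the recursion. The top $d$ is total, with $N_d=N_\xi$. By (3), the other places under $\xi$ are places of $N_\xi$. Such a place $s$ is total if it is total in $N_\xi$. In that case $N_s$ is computed in $N_\xi$, and $j_s$ is the composite embedding. Nothing under any other marker is total.

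In particular, each total site $s$ is the end of stage $\mu_s$ in $N_s$.

A *global family* is a function $x$ on a set of total places, with $x(s)\in N_s$, satisfying Definition 3.5 with $N_\xi$ in place of $M[g\restriction i]$. For families with values in $W_s\cap N_s$, global and internal mean the same thing. Indeed, by (3), $N_\xi$ contains the local names for such families under $\xi$, while $H(t^+)^{N_\xi}\subseteq\bigcup_iM[g\restriction i]$.

*Proof of Proposition 6.1.* Let $k=k_d$, and restrict it to an internal set $I$ of total sites. By induction, total sites have successor degree. So by Definition 3.6(3) and the Easton condition, $\mu$ is not inaccessible. Write $\mu=\lambda^+$.

*Extending $k$.* Let $x$ be a global family with $x(s)\in H(\mu_s^+)^{N_s}$. Apply (D1) and the density of plain markers in $N_s$. We find a plain marker $\zeta(s)$ of $G(s)$ and a name $\dot x(s)\in W_s$ for $x(s)$ over the forcing in the gap of $\zeta(s)$.

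Since $u_d$ fits $k$, the ordinal $k(\zeta)$ is a marker of $u_d$. So $G(d)$ is generic for the forcing in its gap, and we can put
$$k(x)=k(\dot x)^{G(d)}.$$
A $\Delta_0$ statement true at every $s$ is forced by an internal family of conditions $r(s)\in G(s)$, and $k(r)\in G(d)$. Hence this extension of $k$ is well defined and satisfies Łoś's theorem for $\Delta_0$ formulas.

*The model.* The elements of $N_\xi$ are represented by pairs $[F,a]$, where $a<t$ and $F$ is a global family of functions $F(s):\mu_s\to N_s$. We declare $[F,a]\in[F',a']$ if
$$(a,a')\in k\big(s\mapsto\{(\beta,\beta'):F(s)(\beta)\in F'(s)(\beta')\}\big),$$
and similarly for equality. Witnesses can be chosen globally, so Łoś's theorem holds.

For any global family $x$, let $k(x)$ be the element represented by the constant functions with values $x(s)$. Then $[F,a]=k(F)(a)$. This agrees with the previous meaning of $k$, because $[F,a]\mapsto k(F)(a)$ collapses $H(t^+)^{N_\xi}$ onto a transitive set. Put
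$$j_\xi(z)=k(s\mapsto j_s(z)).$$
Clause (3) follows from Definition 3.6(2) and the canonical names for the filters in the gaps.

*Closure.* Let $\langle[F_\alpha,a_\alpha]:\alpha<\lambda\rangle$ be given. For $s$ of degree $\rho^+$, let $F(s)=\langle F_\alpha(s):\alpha<\rho\rangle$. This family is global by (1) for earlier markers.

Let $c_\alpha$ be the constant family with value $\alpha$. By Definition 3.6(3), we have $k(c_\alpha)<t$ and $k(F_\alpha)=k(F)(k(c_\alpha))$. The sequence $\langle(k(c_\alpha),a_\alpha):\alpha<\lambda\rangle$ belongs to $H(t)^{M[g_t]}\subseteq N_\xi$. So the given sequence is represented in $N_\xi$. In particular, $N_\xi$ is wellfounded.

*Covering.* By induction $\mu_s\le j_s(\lambda)$ for $s\in I$, so $t\le j_\xi(\lambda)$.

We claim that for each global family $x$ on $I$ there is one set $Y$ of size at most $\lambda$ with $x(s)\in j_s(Y)$ for all $s$. At most $\lambda$ ends and markers are involved, so it suffices to treat one marker $\zeta$, say at stage $\rho^+$.

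The claim holds at stages up to $\rho$ by induction. By elementarity it holds in $N_\zeta$ at stages up to $j_\zeta(\rho)$. This gives a set of size at most $j_\zeta(\rho)$ in $N_\zeta$ that works for the sites under $\zeta$. Cover it using (2) for $\zeta$. This proves the claim.

Apply the claim to $F$. Since $t\le j_\xi(\lambda)$, every element $[F,a]$ belongs to some $j_\xi(Y)$ with $|Y|\le\lambda$. If this element has size at most $j_\xi(\lambda)$, it is contained in the image of $\bigcup\{y\in Y:|y|\le\lambda\}$. ∎

For a total top $d$, we continue to write $k_d$ for the extension of its point to global families. By Proposition 6.1(1), the proof of Lemma 4.3 also applies to global families.

### 6.2 Comparing total markers

**Lemma 6.2.** *If $\zeta<\xi$ are total markers, then $\zeta$ is a total marker of $N_\xi$, and its embedding there is $j_\zeta\restriction N_\xi$.*

*Proof.* Let $\xi$ have stage $\lambda^+$. By Proposition 6.1(3), $N_\xi$ has the same generic as $V[G]$ below $\xi$. We use induction on $\zeta$.

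By the induction hypothesis and its images under earlier embeddings, the two models have the same total sites before $\zeta$. Moreover, $N_\xi$ assigns the model $j_s(N_\xi)$ to such a site $s$.

The global families of $N_\xi$ on these sites are exactly the global families $x$ of $V[G]$ with $x(s)\in j_s(N_\xi)$. Indeed, such an $x$ involves at most $\lambda$ ends and markers. Its part under a marker $\zeta'$ has size at most $j_{\zeta'}(\lambda)$ in $N_{\zeta'}$, so it belongs to $j_{\zeta'}(N_\xi)$ by closure.

Finally, $j_s(N_\xi)$ is closed under $\mu_s$-sequences in $N_s$. So the construction of Proposition 6.1, carried out in $N_\xi$, produces $j_\zeta(N_\xi)$ and $j_\zeta\restriction N_\xi$. ∎

Call $j_\xi$ *basic* if it is an ultrapower embedding. By Proposition 6.1(2), it is then the ultrapower by an ultrafilter on $\lambda$. It is nontrivial, since $\lambda^{++N_\xi}=\xi<\lambda^{++}$.

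**Corollary 6.3.** *Any two finite iterations of basic embeddings can be continued by finite iterations of basic embeddings to a common model, so that the composite embeddings agree.*

*Proof.* Let $j_\zeta$ and $j_\xi$ be basic, with $\zeta<\xi$. Then $j_\zeta\restriction N_\xi$ is basic in $N_\xi$, by Lemma 6.2 and closure. Also $j_\zeta(j_\xi)$ is basic in $N_\zeta$, by elementarity. These embeddings have the same target, and
$$(j_\zeta\restriction N_\xi)\circ j_\xi=j_\zeta(j_\xi)\circ j_\zeta.$$
So two single steps can be completed to a commuting square with at most one step on each remaining side. By elementarity the same holds in every iterate. Fill in a finite grid of such squares. ∎

## 7 The ultrafilters of the extension

We now show that every ultrapower embedding of $V[G]$ is a finite iteration of basic embeddings.

Let $I$ be an internal set of total sites. Let $\mathcal B(I)$ be the algebra of global families $A$ with $A(s)\subseteq\mu_s$. An ultrafilter $Z$ on $\mathcal B(I)$ is *uniform* if it contains every family of nonempty final segments.

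Let $\mathrm{Ult}(I,Z)$ be the ultraproduct formed from the global families of functions $F(s):\mu_s\to N_s$. The maps $j_s$ induce an elementary embedding of $V[G]$ into it.

### 7.1 Sealing

The next lemma says that a ladder destroys $Z$ unless the generics at the tops prevent it.

**Lemma 7.1.** *Let $Z$ be a uniform countably complete ultrafilter on $\mathcal B(I)$. Then there are an internal set $J$ of total tops whose points concentrate on $I$, and an internal family of intervals $S_d=[\alpha_d,\sigma_d)$ with $\sigma_d<\mu_d$, such that*
$$\forall A\in Z\ \exists d\in J\quad k_d(A)\cap S_d\ne\emptyset.$$

*Proof.* Suppose $p_0$ forces that this fails. By Lemmas 4.1 and 4.2, we may assume that $p_0$ specifies a local name for $I$ and has every element of $I$ among its sites. We build a descending sequence $\langle p_n:n<\omega\rangle$ in $V$.

Given $p_n$, pass to a generic extension containing it. Let $J_n$ be the set of tops of $p_n$ whose points concentrate on $I$. These tops are total, since a point at a higher stage under a marker concentrates on sites under that marker. Let $\sigma_d^n$ be the height of $p_n(d)$. By assumption there is $A_n\in Z$ with
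$$k_d(A_n)\cap[\alpha_d,\sigma^n_d)=\emptyset\qquad\text{for all }d\in J_n.$$

By (D1) and density, every subset of a stage $\mu$ equals $B_i^G$ for arbitrarily large Cohen coordinates $i$ of $G(\mu)$. Applying this in each $N_s$, choose an internal family of Cohen coordinates $i_n(s)\ge\ell_{p_n}(s)$ with $B^G_{i_n(s)}=A_n(s)$. Choose $\varepsilon_n$ so that $Z$ contains the family
$$C_n(s)=\{\beta\in A_n(s):X_{i_n(s)}(\beta)\text{ has parity }\varepsilon_n\}.$$

For $d\in J_n$, the ordinal $k_d(i_n)$ is a Cohen coordinate in the support of $u_d$, and the set it determines is $k_d(A_n)$. So some condition in $G(d)$ excludes every element of $[\alpha_d,\sigma_d^n)$ from $B_{k_d(i_n)}$.

By Lemmas 4.1, 4.2 and 4.5, there is $p_{n+1}$ overtaking $p_n$ that forces all of the above, for a particular $\varepsilon_n$ and a particular local name for $i_n$. We also arrange that it has each $i_n(s)$ in its template at $s$, and that it makes these exclusions at each $d\in J_n$.

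Let $\delta(s)=\sup_n\ell_{p_n}(s)$. Form the canonical bound of the sequence, with one change: for $s\in I$, put the ladder $\langle(i_n(s),\varepsilon_n):n<\omega\rangle$ at $\delta(s)$ instead of a blank. By Theorem 4.6(2), (B1) holds.

We check (B2) at a top $d$. By $(*)$, the union there has length $k_d(\delta)$. If $k_d$ does not concentrate on $I$, then $u_d$ has a blank at $k_d(\delta)$. Otherwise $u_d$ has the ladder $\langle(k_d(i_n),\varepsilon_n):n<\omega\rangle$ there. Consider its requirement at some $\beta$ below the height of the union.

- If $\beta<\alpha_d$, then the strings of $u_d$ at $k_d(i_n)$ are defined at $\beta$ for all large $n$. The requirement is inherited from $u_d$.
- If $\beta\ge\alpha_d$, then for all large $n$ we have $d\in J_n$ and $\beta<\sigma_d^n$. So $p_{n+1}$ excludes $\beta$ from $B_{k_d(i_n)}$.

Thus the bound exists. By Lemma 3.4 in $N_s$, it forces that $\bigcap_nC_n(s)$ is bounded in $\mu_s$ for every $s\in I$. It also forces $\bigcap_nC_n\in Z$. This contradicts uniformity. ∎

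### 7.2 Transferring an ultrafilter to the tops

Fix $I$, $Z$, $J$ and $\langle S_d:d\in J\rangle$ as in Lemma 7.1.

**Lemma 7.2.** *For every global family of functions $c_d:S_d\to\mu_d$, there is a global family of functions $X(s):\mu_s\to\mu_s$ on $I$ with $k_d(X)\restriction S_d=c_d$ for all $d\in J$.*

*Proof.* Each $c_d$ has hereditary size less than $\mu_d$, so it belongs to $W_d$, and the family has a local name. Start with any condition that specifies local names for all the data and has the elements of $I$ and $J$ among its places.

Take an $\omega$-sequence of successively overtaking extensions, and form its canonical bound. This has a blank at $\delta(s)$ for every $s\in I$. By $(*)$, at each $d\in J$ it stops just before the Cohen coordinate $k_d(\delta)$ of $u_d$.

The string of $u_d$ at this coordinate has length $\alpha_d$. Extend it by $c_d$, and continue with $u_d$ until its next Cohen coordinate. Using the local name, we can do this at all $d\in J$ at once. The resulting condition forces that $X(s)=X_{\delta(s)}$ is as required. Apply genericity. ∎

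For a global family $F$ of functions $F(s):\mu_s\to N_s$ on $I$, let
$$\pi(F)(d)=k_d(F)\restriction S_d.$$

**Lemma 7.3.** *Every global family of functions $F'(d):S_d\to N_d$ on $J$ is of the form $\pi(F)$.*

*Proof.* Choose globally representations $F'(d)=k_d(x_d)(a_d)$ with $a_d<\mu_d$. Apply Lemma 4.3 to the families $x_d$ to obtain $y$. Let $z(s):\mu_s\to N_s$ enumerate all values of the functions in $y(s)$.

Then $F'(d)=k_d(z)(b_d)$ for a global family of ordinals $b_d<\mu_d$. By Lemma 7.2 there is $X$ such that $k_d(X)$ has constant value $b_d$ on $S_d$. Put
$$F(s)(\beta)=z(s)\big(X(s)(\beta)\big)(\beta)$$
wherever this is defined, and $F(s)(\beta)=\emptyset$ elsewhere. ∎

In particular, $A\mapsto\langle k_d(A)\cap S_d:d\in J\rangle$ maps $\mathcal B(I)$ onto the algebra of global families of subsets of the $S_d$. It preserves complements and countable unions. By Lemma 7.1, it sends no element of $Z$ to zero. So the image $Z'$ of $Z$ is a countably complete ultrafilter.

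Let $\mathrm{Ult}(J,Z')$ be the corresponding ultraproduct of the functions $F'(d):S_d\to N_d$. By Łoś's theorem and Lemma 7.3, $\pi$ induces an isomorphism
$$\mathrm{Ult}(I,Z)\cong\mathrm{Ult}(J,Z').\tag{$**$}$$
It commutes with the embeddings of $V[G]$ and sends $[s\mapsto\mu_s]$ to $[d\mapsto\mu_d]$.

### 7.3 Proof of the Ultrapower Axiom

**Theorem 7.4.** *Every ultrapower embedding of $V[G]$ is a finite iteration of basic embeddings.*

*Proof.* Let $j:V[G]\to N^*$ be a nontrivial ultrapower embedding. The *depth* of a top is the number of markers in the chain leading to it.

A *presentation* of $j$ is an elementary embedding $h:N\to N^*$ of one of two kinds. The trivial presentation is $j$ itself. In a nontrivial presentation:

- $N$ is the ultraproduct of the models $N_d$, formed from global families, by an ultrafilter on an internal set $J$ of total tops of a fixed depth;
- $h$ commutes with the embeddings of $V[G]$;
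- $\nu(h)<h([d\mapsto\mu_d])$.

For a nontrivial presentation, let $\lambda^+$ be the cardinal of $N$ represented by the stages of the markers of the tops $d$. Choose a presentation for which $\nu=\nu(h)$ is least.

**Claim.** *The presentation is nontrivial, and $\nu<h(\lambda^+)$.*

Suppose not. Then $\nu>\omega$. By Lemma 2.2, $\nu$ is regular in $N^*$. Let $y$ be the generator given by that lemma, and fix an Easton set $E\in N$ of stages with $\nu\in h(E)$.

In the trivial case, let $I$ be the set of ends of the stages in $E$. Otherwise write $E=[d\mapsto E_d]$. We may assume that the elements of $E_d$ are below $\mu_d$ and are at least the stage of the marker of $d$. Let $I$ consist of the ends of these stages in the models $N_d$.

In either case $I$ is an internal set of total sites, and the global families on $I$ represent exactly the functions on $E$ in $N$. So we can derive an ultrafilter $Z$ on $\mathcal B(I)$ from $h$ using $(\nu,y)$. By Lemma 2.2, $Z$ is uniform, and $\mathrm{Ult}(I,Z)\cong N^*$ with $[s\mapsto\mu_s]$ corresponding to $\nu$. As $N^*$ is wellfounded, $Z$ is countably complete.

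Apply Lemma 7.1 and $(**)$ to obtain $J'$, $\langle S_d:d\in J'\rangle$ and $Z'$. By countable completeness, we may assume that all tops in $J'$ have the same depth. Let $N'$ be the ultraproduct of the $N_d$ by the projection of $Z'$ to $J'$, and let $h':N'\to N^*$ be the natural embedding.

Over the range of $h'$, the model $N^*$ is generated by the ordinal represented by the identity functions on the $S_d$. Therefore
$$\nu(h')\le\max\big(\omega,h'([d\mapsto\sigma_d])\big)<h'([d\mapsto\mu_d])=\nu.$$
So $h'$ is a presentation contradicting the minimality of $\nu$. This proves the claim.

Each $d\in J$ is the top of a total marker in some model $N_d^-$. This model is $V[G]$ at depth one, and otherwise is the model of the preceding marker in the chain. Let $N^-$ be the corresponding ultraproduct of the models $N^-_d$.

By Łoś's theorem, $N$ is the target of the embedding $e:N^-\to N$ of a total marker of $N^-$ at stage $\lambda^+$. In particular, $N^-$ is wellfounded and $N$ is closed under $\lambda$-sequences in $N^-$.

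By the claim and Lemma 2.2, $h$ is the ultrapower of $N$ by an $N$-ultrafilter $U$ on $\lambda$. By closure, $U$ is also an $N^-$-ultrafilter. Its ultrapower $i:N^-\to N^\dagger$ satisfies $i(N)=N^*$ and $i\restriction N=h$. Hence $N^\dagger$ is wellfounded, and
$$j=i(e)\circ j^\dagger,$$
where $j^\dagger:V[G]\to N^\dagger$ is the composite embedding.

Since $j$ is an ultrapower embedding, so is $i(e)$. Thus $i(e)$ is basic in $N^\dagger$. Say it is the ultrapower by $D\in N^\dagger$, and let $[f]_D$ generate $N^*$ over the range of $j$.

Every $x\in N^\dagger$ is then the $D$-almost everywhere value of $j^\dagger(F)\circ f$ for some $F\in V[G]$. So $N^\dagger=\mathrm{Hull}(j^\dagger,\{f,D\})$, and $j^\dagger$ is an ultrapower embedding. It is strictly below $j$ in the Rudin–Keisler order, because $N^\dagger\ne N^*$. The theorem follows by induction on that order. ∎

*Proof of Theorem 1.1.* The preservation statements are Corollary 4.7 and Theorem 5.3. By Theorem 7.4 and Corollary 6.3, any two ultrapower embeddings of $V[G]$ can be completed to a commuting square by finite iterations of basic embeddings. Such iterations are internal ultrapower embeddings. So UA holds in $V[G]$. ∎

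### 7.4 Questions

An ultrafilter is irreducible if its embedding has no proper factorization into two internal ultrapower embeddings. By Theorem 7.4, every nonprincipal irreducible ultrafilter of $V[G]$ is basic. So by Proposition 6.1, an irreducible uniform ultrafilter on a cardinal $\delta$ has an ultrapower closed under $\delta$-sequences. This includes the case of inaccessible $\delta$, which was left open under UA in [7]. We do not know whether UA alone suffices in that case.

Theorem 1.1 does not settle whether strongly compact and supercompact cardinals are equiconsistent over ZFC. By Corollary 1.2, that problem is equivalent to the following.

**Question 7.5.** If a strongly compact cardinal is consistent, is it consistent with UA?

Lemma 5.2(A) requires the critical point to be sent above the size of the domain of the embedding.

**Question 7.6.** Does $\mathbb P$ preserve huge cardinals or rank-into-rank embeddings?

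## References

[1] A. W. Apter, E. Kaplan and A. Poveda. The number of measures on very large measurable cardinals. arXiv:2603.11710.

[2] A. W. Apter and S. Shelah. On the strong equality between supercompactness and strong compactness. *Trans. Amer. Math. Soc.* 349, 1997.

[3] A. Beller, R. Jensen and P. Welch. *Coding the Universe.* Cambridge University Press, 1982.

[4] O. Ben-Neria and E. Kaplan. A Kunen-like model with a critical failure of the continuum hypothesis. arXiv:2412.05493.

[5] S.-D. Friedman and P. Holy. Condensation and large cardinals. *Fund. Math.* 215, 2011.

[6] S.-D. Friedman and M. Magidor. The number of normal measures. *J. Symbolic Logic* 74, 2009.

[7] G. Goldberg. The Ultrapower Axiom and the equivalence between strong compactness and supercompactness. arXiv:1810.05058.

[8] G. Goldberg. *The Ultrapower Axiom.* De Gruyter, 2022.

[9] G. Goldberg and G. Sargsyan. Measures in Nairian models, I. arXiv:2610.19088.

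[10] E. Kaplan. Preserving abstract comparison principles by forcing over canonical inner models. arXiv:2609.06803.

[11] K. Kunen. Saturated ideals. *J. Symbolic Logic* 43, 1978.

[12] M. Magidor. On the role of supercompact and extendible cardinals in logic. *Israel J. Math.* 10, 1971.

[13] T. K. Menas. On strong compactness and supercompactness. *Ann. Math. Logic* 7, 1974/75.

[14] T. K. Menas. Consistency results concerning supercompactness. *Trans. Amer. Math. Soc.* 223, 1976.

[15] W. J. Mitchell. Adding closed unbounded subsets of $\omega_2$ with finite forcing. *Notre Dame J. Formal Logic* 46, 2005.
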